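\documentclass[10pt, a4paper]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\gt}{g_4^{\mathrm{top}}}
\newcommand{\gc}{g_{\Z}^{\mathrm{c}}}
\newcommand{\gtc}{g_{\Z}^{\mathrm{t.c.}}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\cg}{\overline{\sigma}}

\begin{document}
\title{A note on the complexity of slicing knots}
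\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is NP-hard to decide whether a knot in the 3-sphere is ribbon, smoothly slice, or topologically slice, and that it is NP-hard even to approximate its 4-genera or its concordance $\Z$-genus. Among topologically slice knots, it remains NP-hard to decide smooth sliceness, or smooth concordance to a knot with trivial Alexander polynomial. Topological sliceness is coNP-hard as well.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
A knot $K$ in $S^3$ is \emph{topologically slice} if it bounds a locally flat disk in $B^4$, \emph{smoothly slice} if the disk can be chosen smooth, and \emph{ribbon} if it can moreover be chosen without local maxima. Allowing oriented surfaces in place of disks gives the 4-genera $\gt(K)$ and $g_4(K)$. The \emph{$\Z$-genus} is the least genus of such a locally flat surface whose complement has infinite cyclic fundamental group. Following Miller-Park~\cite{MP}, we write $\gc(K)$ and $\gtc(K)$ for the least $\Z$-genus in the smooth and in the topological concordance class of $K$. By work of Freedman~\cite{FQ}, $\gc(K)=0$ exactly when $K$ is smoothly concordant to a knot with trivial Alexander polynomial. We have
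\[\gt(K)\leq \gtc(K)\leq \gc(K)\qquad\text{and}\qquad \gt(K)\leq g_4(K),\]
and all four invariants vanish on ribbon knots.

Hedden-Livingston-Ruberman~\cite{HLR} found topologically slice knots with $\gc>0$, and Miller-Park showed that $\gc$ is unbounded on topologically slice knots. Like the arguments of Casson-Gordon~\cite{CG}, these proofs must rule out every metabolizer of a linking form, and there can be exponentially many. We show that, unless $\mathrm{P}=\NP$, no method determines any of the four invariants efficiently, or even decides whether it is zero.

\begin{theorem}\label{thm:main}
It is NP-hard to decide whether a knot is ribbon, whether it is smoothly slice, and whether it is topologically slice. More precisely, a polynomial time algorithm assigns to each 3-CNF formula $\varphi$ a diagram of an algebraically slice knot $K_\varphi$ such that:
\begin{enumerate}
\item if $\varphi$ is satisfiable, then $K_\varphi$ is ribbon;
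\item if $\varphi$ is unsatisfiable, then $\gt(\#^kK_\varphi)> k/2$ for every $k\geq 1$.
\end{enumerate}
\end{theorem}

It follows that having finite order in either concordance group is also NP-hard to decide. Since each of the four genera is at most the crossing number, the exponent in the next statement cannot be improved.

\begin{corollary}\label{cor:approx}
For each $\varepsilon>0$, given a knot diagram with $c$ crossings, it is NP-hard to distinguish the case that the knot is ribbon from the case that $\gt\geq c^{1-\varepsilon}$.
\end{corollary}

Theorem~\ref{thm:main} rests on topological obstructions. Our second result shows that the purely smooth question studied in \cite{HLR,MP} is hard on its own.

\begin{theorem}\label{thm:smooth}
A polynomial time algorithm assigns to each 3-CNF formula $\varphi$ a diagram of a topologically slice knot $K'_\varphi$ which is ribbon if $\varphi$ is satisfiable, and has $\gc(K'_\varphi)>0$ otherwise.
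\end{theorem}

One might expect sliceness to be a search problem, in which a slice disk is hard to find but easy to exhibit. In the topological category this fails too, unless $\NP=\coNP$.

\begin{theorem}\label{thm:conp}
It is coNP-hard to decide whether a knot is topologically slice. Hence, unless $\NP=\coNP$, topological sliceness lies in neither $\NP$ nor $\coNP$.
\end{theorem}

Here is a sketch of the arguments. For Theorem~\ref{thm:main} we start from a connected sum of copies of $9_{46}$, whose Seifert surface has one band for each literal. A truth assignment selects bands to cut. We knot the bands of each clause together in such a way that cutting any one of them undoes the knotting up to ribbon concordance. The average Casson-Gordon signature over a subspace of characters then becomes a sum of nonnegative terms that detect violated clauses. For Theorem~\ref{thm:smooth} we place $K_\varphi$ inside a knot from the family of Cochran-Harvey-Horn~\cite{CHH} and Cha-Kim~\cite{CK}, and follow their strategy of excluding one metabolizer by correction terms and the other by $L^2$-signatures. For Theorem~\ref{thm:conp} we reduce a word problem in the groups of ribbon disks to sliceness, and encode in it a divisibility problem of Plaisted~\cite{Pla}.

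For comparison, deciding whether a knot in $S^3$ has Seifert genus at most $g$ lies in $\NP\cap\coNP$, by Agol-Hass-Thurston~\cite{AHT} and Lackenby~\cite{Lac}. Kuperberg-Samperton~\cite{KS} proved hardness results for coloring invariants of knots. The closest earlier work we know is that of de Mesmay-Rieck-Sedgwick-Tancer~\cite{dMRST}, who showed that several 4-dimensional invariants of links, including the 4-ball Euler characteristic, are NP-hard to compute (see also \cite{KT}). We borrow from them the idea of representing a clause by a Brunnian configuration. Their reductions need links with many components and do not address sliceness.

No algorithm is known to decide whether a knot is slice, and we do not settle whether one exists. Our proof of Theorem~\ref{thm:conp} uses Freedman's work to produce disks, so the following also remains open.

\begin{problem}
Is it coNP-hard to decide whether a knot is smoothly slice, or whether it is ribbon?
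\end{problem}

\subsection*{Notation and conventions}
Knots are oriented and are given by diagrams. Slice disks are locally flat unless we call them smooth. We write $U$ for the unknot, $-K$ for the concordance inverse of $K$, $X_K$ for its exterior, $M_K$ for its 0-surgery, and $\Sigma_m(K)$ for its $m$-fold cyclic branched cover. To \emph{infect} a link along an unknot $\gamma$ by a knot $J$ is to tie the strands passing through $\gamma$ into $J$, without twisting. This replaces a neighborhood of $\gamma$ by $X_J$, and we identify $\gamma$ with the meridian of $J$. If $J$ is ribbon, then the infected link is ribbon concordant to the original one, meaning that it is reduced to the original one by saddles and minima forming a concordance.

A formula $\varphi$ has $n$ variables $v_1,\dots,v_n$, and each clause involves three distinct variables. Satisfiability of such formulas is NP-complete. The symbol $[\,\cdot\,]$ is $1$ if the enclosed statement holds and $0$ otherwise.

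\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
For a character $\chi\colon H_1(\Sigma_2(K))\to\F_3$, let $\cg(K,\chi)$ denote the Casson-Gordon signature $\sigma_1\tau(K,\chi)$. Our first ingredient is a special case of Gilmer's genus bound; see \cite{FMP} for its formulation in the locally flat category.

\begin{proposition}[{\cite[Theorem 1]{Gil82}}]\label{prop:gilmer}
Suppose that $H_1(\Sigma_2(K))\cong\F_3^{2d}$, that $K$ has signature zero, and that $\gt(K)=g$. Then there is a space $H$ of characters with $\dim H\geq d-g$ such that $|\cg(K,\chi)|\leq 4g$ for all $\chi\in H$.\qed
\end{proposition}

We compute these signatures as follows. Here $\sigma_J$ is the Tristram-Levine signature function and $\omega=e^{2\pi i/3}$.

\begin{proposition}[\cite{Gil83,Lit}]\label{prop:litherland}
The invariant $\cg$ is additive under connected sum. If $K$ is obtained from $R$ by infection by $J$ along a curve $\gamma$ with $\mathrm{lk}(\gamma,R)=0$, then $H_1(\Sigma_2(K))$ is identified with $H_1(\Sigma_2(R))$, and for a lift $\widetilde\gamma$ of $\gamma$ we have
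\[\pushQED{\qed}\cg(K,\chi)=\cg(R,\chi)+2\sigma_J\big(\omega^{\chi(\widetilde\gamma)}\big).\qedhere\popQED\]
\end{proposition}

The other ingredient translates satisfiability into linear algebra. Let $\mathcal L$ be the set of the $2n$ literals of $\varphi$. A \emph{constraint} is a subset of $\mathcal L$ which is either a pair $\{v_i,\overline v_i\}$ or the set of literals in a clause. Thus a satisfying assignment makes some literal in each constraint true.

Let $\F$ be a field, let $y_\ell$ for $\ell\in\mathcal L$ be the coordinate functions on $\F^{\mathcal L}$, and set $y_T=\sum_{\ell\in T}y_\ell$. For a subspace $H\subseteq \F^{\mathcal L}$ define
\[e_S(H)=\sum_{T\subseteq S}(-1)^{|T|+1}\big[\,y_T|_H\neq0\,\big]\qquad\text{and}\qquad e(H)=\sum_S e_S(H),\]
where $S$ runs over all constraints.

\begin{lemma}\label{lem:key}
We always have $e(H)\geq0$. If $\varphi$ is unsatisfiable and $\dim H\geq n$, then $e(H)\geq1$.
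\end{lemma}

\begin{proof}
Restrict all functions to $H$. If $y_\ell=0$ for some $\ell\in S$, then the terms of $T$ and $T\cup\{\ell\}$ cancel for each $T\subseteq S\smallsetminus\{\ell\}$, so $e_S(H)=0$. Suppose instead that $y_\ell\neq0$ for all $\ell\in S$. If $|S|=2$, then $e_S(H)=2-[y_S\neq0]\geq1$. If $|S|=3$, then the singletons contribute $3$ and the pairs at least $-3$, so $e_S(H)\geq[y_S\neq0]$. This proves the first claim.

Now assume that $\dim H\geq n$ and $e(H)=0$. For each $i$, at least one of $y_{v_i}$ and $y_{\overline v_i}$ vanishes. As the $y_\ell$ span the dual of $H$, exactly one of the two vanishes, and the $n$ remaining functions are linearly independent. Declare a literal $\ell$ to be true when $y_\ell=0$. A clause $S$ with no true literal would have $y_S\neq0$ by independence, and hence $e_S(H)\geq1$. So this assignment satisfies $\varphi$.
\end{proof}

\begin{example}\label{exl:main}
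The knot $9_{46}$ bounds a disk with two unknotted, untwisted bands, with Seifert matrix $V=\left(\begin{smallmatrix}0&2\\1&0\end{smallmatrix}\right)$. Let $F$ be the boundary connected sum of $n$ copies of this surface. Label the bands of the $i$th copy by $v_i$ and $\overline v_i$, and let $m_\ell$ be a meridian of the band $\ell$.

For each constraint $S$, choose a cylinder $D^2\times[0,1]$ away from $F$ and from the other cylinders. Isotope $F$ by pulling out fingers from its bands, so that it meets this cylinder in one vertical strip from each band $\ell\in S$. We arrange that the strips are oriented upwards and lie over tiny arcs at distinct vertices of a triangle in $D^2$. For nonempty $T\subseteq S$, let $\gamma_{S,T}$ be the boundary of a thin neighborhood in $D^2$ of the convex hull of the arcs belonging to $T$. Number the elements of $S$, and place these curves at increasing heights in the order
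\begin{equation}\label{eq:gray}
1,\quad 12,\quad 2,\quad 23,\quad 123,\quad 13,\quad 3,
\end{equation}
using only the first three entries if $|S|=2$. The curves from all the cylinders form an unlink in $S^3$ disjoint from $F$, and $\gamma_{S,T}$ is homologous in $S^3\smallsetminus F$ to $\sum_{\ell\in T}m_\ell$.

Let $J_N$ be the connected sum of $N$ left-handed trefoils, so that $\sigma_{J_N}(\omega^{\pm1})=2N$. Define $K_{\varphi,N}$ by infecting $\partial F=\#^n9_{46}$ along each $\gamma_{S,T}$, using $J_N$ when $|T|$ is odd and $-J_N$ when $|T|$ is even. The infections do not change the Seifert matrix, so $K_{\varphi,N}$ is algebraically slice. Each finger can be drawn with a bounded number of straight segments, and each infection involves at most six strands and adds $O(N)$ crossings. So we can draw $K_{\varphi,N}$ in time polynomial in $N$ and the length of $\varphi$.
\end{example}

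\begin{proposition}\label{prop:ribbon}
If $\varphi$ is satisfiable, then $K_{\varphi,N}$ is ribbon for every $N$.
\end{proposition}

\begin{proof}
Fix a satisfying assignment, and cut the $n$ bands labeled by true literals. After retracting the cut bands, these $n$ saddle moves leave a link $L$, obtained by performing the same infections on the boundary of the surface $F'$ formed by the disk and the other $n$ bands. Since $F'$ is a boundary connected sum of unknotted, untwisted annuli, $\partial F'$ is an unlink with $n+1$ components.

In each cylinder some strip $\ell$ has disappeared. Now $\gamma_{S,T}$ is isotopic within its level to $\gamma_{S,T\smallsetminus\{\ell\}}$, where the curve for the empty set bounds a disk missing the link and can be ignored. Deleting $1$, $2$, or $3$ from \eqref{eq:gray} gives, respectively,
\[(\emptyset,2,2,23,23,3,3),\qquad(1,1,\emptyset,3,13,13,3),\qquad(1,12,2,2,12,1,\emptyset).\]
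In each list the nonempty entries can be removed by repeatedly deleting two equal adjacent entries, and the two members of each such pair carry the knots $J_N$ and $-J_N$. The same holds for the lists $(\emptyset,2,2)$ and $(1,1,\emptyset)$ arising when $|S|=2$.

Two equal adjacent entries represent parallel curves, so together they amount to one infection by the ribbon knot $J_N\#-J_N$. This can be removed by a ribbon concordance. Hence $L$ is ribbon concordant to $\partial F'$, and bounds $n+1$ disjoint ribbon disks. Adding the $n$ saddles gives a ribbon disk for $K_{\varphi,N}$.
\end{proof}

We can now finish the proof. Fix an integer $C$ such that $|\cg(9_{46},\chi)|\leq C$ for each of the nine characters $\chi$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $N=(n+1)(Cn+2)$ and $K_\varphi=K_{\varphi,N}$. In view of Proposition~\ref{prop:ribbon}, only (2) remains.

Since $V+V^T=\left(\begin{smallmatrix}0&3\\3&0\end{smallmatrix}\right)$, the lifts of the $m_\ell$ to one copy of $S^3\smallsetminus F$ form a basis of $H_1(\Sigma_2(K_\varphi))\cong\F_3^{2n}$. We thus identify the space of characters with $\F_3^{\mathcal L}$, and $\chi$ takes the value $y_T(\chi)$ on a lift of $\gamma_{S,T}$. By Proposition~\ref{prop:litherland},
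\[\cg(K_\varphi,\chi)\geq -Cn+4N\sum_S\sum_{T\subseteq S}(-1)^{|T|+1}[\,y_T(\chi)\neq0\,].\]
A nonzero linear function on a vector space over $\F_3$ is nonzero at two thirds of its points. Therefore the average of $\cg(K_\varphi,\chi)$ over a subspace $H'$ is at least $\frac{8N}{3}e(H')-Cn$.

Suppose that $\varphi$ is unsatisfiable and that $g=\gt(\#^kK_\varphi)\leq k/2$. Let $H\subseteq(\F_3^{\mathcal L})^k$ be given by Proposition~\ref{prop:gilmer}, and let $H_1,\dots,H_k$ be its projections to the factors. If $a$ of these have dimension at least $n$, then
\[nk-g\leq\dim H\leq 2na+(n-1)(k-a),\]
so $a\geq (k-g)/(n+1)\geq k/(2n+2)$. By Lemma~\ref{lem:key} we have $\sum_je(H_j)\geq a$. Averaging $\cg(\#^kK_\varphi,\chi)$ over $H$ now gives
\[2k\geq 4g\geq\frac{8N}{3}\,a-Cnk\geq\frac43(Cn+2)k-Cnk>2k,\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
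We may assume $\varepsilon<1$. If our diagram of $K_\varphi$ has $c_0$ crossings, put $k=\lceil(2c_0)^{1/\varepsilon}\rceil$. Then $\#^kK_\varphi$ has a diagram with $c=kc_0$ crossings, which is polynomial in the length of $\varphi$, and $c^{1-\varepsilon}\leq c_0k^{1-\varepsilon}\leq k/2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:smooth}}\label{sec:smooth}
We first recall some higher-order concordance obstructions, which we also need in Section~\ref{sec:conp}. The rational derived series of a group $\pi$ is defined by $\pi^{[0]}=\pi$ and $\pi^{[j+1]}=\ker(\pi^{[j]}\to H_1(\pi^{[j]};\Q))$. A group is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients. Each $\pi/\pi^{[j]}$ is PTFA, and any homomorphism from $\pi$ to a PTFA group kills some $\pi^{[j]}$. Let $\rho_0(J)$ be the average of $\sigma_J$ over the circle, so that $\rho_0(\pm J_N)=\pm4N/3$.

\begin{proposition}\label{prop:rho}
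Let $R$ be a knot with a diagram having $c\geq1$ crossings. Let $K$ be obtained from $R$ by infection by knots $A_i$ along the components $\gamma_i$ of an unlink, where $\mathrm{lk}(\gamma_i,R)=0$. Suppose that $\pi$ is the fundamental group of a slice disk exterior for $K$, and that every $\gamma_i$ lies in $\pi^{[j]}$. Then
\[\Big|\sum_{\gamma_i\notin\pi^{[j+1]}}\rho_0(A_i)\Big|<10^8c.\]
\end{proposition}

\begin{proof}
The von Neumann $\rho$-invariant of $M_K$ over $\pi/\pi^{[j+1]}$ vanishes by \cite[Theorem 4.2]{COT}. Each $\pi_1(X_{A_i})$ is normally generated by $\gamma_i$, so it has abelian image in this group. By \cite[Lemma 2.3]{CHL}, the $\rho$-invariant is then the displayed sum plus a $\rho$-invariant of $M_R$. The latter has absolute value at most $69713280\,c$ by \cite[Theorem 1.9]{Cha}.
\end{proof}

Now let $W$ be a slice disk exterior with boundary $M$, and consider a nontrivial homomorphism from $\pi_1(W)$ to a PTFA group $\Gamma$ which is nontrivial on the meridian. The ring $\Lambda=\Q\Gamma$ has a skew field of fractions $\K$, and $H_*(W;\K)=H_*(M;\K)=0$ by \cite[Section 2]{COT}. Hence Poincar\'e duality and the Bockstein map give a bijection
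\[\theta\colon H^1(M;\K/\Lambda)\longrightarrow H_2(M;\K/\Lambda)\longrightarrow H_1(M;\Lambda).\]
Write $P_W$ for the kernel of $H_1(M;\Lambda)\to H_1(W;\Lambda)$. The next lemma is standard; compare \cite[Theorem 4.4]{COT} and \cite[Section 6]{CHL}.

\begin{lemma}\label{lem:duality}
\begin{enumerate}
\item The map $\theta$ takes the image of $H^1(W;\K/\Lambda)$ onto $P_W$. In particular, $\theta^{-1}(x)$ evaluates to zero on $y$ for all $x,y\in P_W$.
\item Suppose that $M$ contains a knot exterior $X_L$ whose group has infinite cyclic image in $\Gamma$. Then the kernel of the map from the rational Alexander module of $L$ to $H_1(W;\Lambda)$ is isotropic for the Blanchfield form of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Duality takes the image of $H^1(W;\K/\Lambda)$ to that of $H_3(W,M;\K/\Lambda)$, which is the kernel of $H_2(M;\K/\Lambda)\to H_2(W;\K/\Lambda)$. The Bockstein isomorphisms identify this kernel with $P_W$, proving (1).

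For (2), let $u\in\Gamma$ be the image of the meridian of $L$. Each component of the preimage of $X_L$ in the $\Gamma$-cover is its infinite cyclic cover. Given classes $x,y$ in one such component, $\Delta_L(u)x$ bounds a 2-chain there, and the value of $\theta^{-1}(x)$ on $y$ is computed by intersecting this chain with $y$ and dividing by $\Delta_L(u)$. Up to sign and conjugation, the result is the image of the Blanchfield pairing of $x$ and $y$ under $\Q(u)/\Q[u^{\pm1}]\to\K/\Lambda$. This map is injective because $\Lambda$ is free over $\Q[u^{\pm1}]$ on a basis containing $1$. So (2) follows from (1).
\end{proof}

\begin{example}\label{exl:smooth}
Let $D$ be the positive untwisted Whitehead double of the right-handed trefoil. As in \cite{CK}, let $R(L,D)$ be obtained from $9_{46}$ by tying a knot $L$ into one band and $D$ into the other, and let $\alpha$ be the meridian of the band carrying $L$. Cutting a band leaves two untwisted parallel copies of the knot in the other band. So $R(L,D)$ is always topologically slice, and it is ribbon if $L$ is.

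Let $P_+$ be the twisted Whitehead pattern for which $P_+(U)$ is the stevedore knot, and let $P_-$ be its mirror image. The knots $P_\pm(U)$ are ribbon, and their nonzero rational Alexander modules are generated by the axes of the patterns. Let $c$ be the number of crossings in a standard diagram of
\[R'=R\big(P_+(P_-(\#^n9_{46})),D\big).\]
Set $N=10^8c$ and define
\[K'_\varphi=R\big(P_+(P_-(K_{\varphi,N})),D\big).\]
This knot is topologically slice and can be drawn in polynomial time. By Proposition~\ref{prop:ribbon}, it is ribbon if $\varphi$ is satisfiable.
\end{example}

\begin{proposition}\label{prop:alpha}
Suppose that $\varphi$ is unsatisfiable. If $W$ is any slice disk exterior for $K'_\varphi$ and $\pi=\pi_1(W)$, then $\alpha\in\pi^{[2]}$.
\end{proposition}

\begin{proof}
The boundary of $W$ contains the exteriors $X_1\supset X_2\supset X_3$ of the knots $P_+(P_-(K_{\varphi,N}))$, $P_-(K_{\varphi,N})$, and $K_{\varphi,N}$. Their meridians are $\mu_1=\alpha$ and the axes $\mu_2$ and $\mu_3$ of the two patterns. All winding numbers are zero, so $\pi_1(X_j)$ maps into $\pi^{[j]}$.

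Suppose that $\mu_1\notin\pi^{[2]}$. Whenever $\mu_j\notin\pi^{[j+1]}$, Lemma~\ref{lem:duality}(2) applies to $X_j$ with $\Gamma=\pi/\pi^{[j+1]}$. It shows that the kernel of the map from the rational Alexander module of $X_j$ to $H_1(\pi^{[j+1]};\Q)$ is isotropic. For $j=1,2$ the Blanchfield form is nonsingular and $\mu_{j+1}$ generates the module, so $\mu_{j+1}\notin\pi^{[j+2]}$. For $j=3$ we obtain an isotropic submodule $P$ of the rational Alexander module of $K_{\varphi,N}$.

Since $V$ is nonsingular, the lifts of the $m_\ell$ form a $\Q$-basis of this module, so its dual is $\Q^{\mathcal L}$. The annihilator $H\subseteq\Q^{\mathcal L}$ of $P$ has dimension at least $n$. Each curve $\gamma_{S,T}$ lies in $\pi^{[4]}$, and it lies outside $\pi^{[5]}$ exactly when $y_T|_H\neq0$. As $K'_\varphi$ is obtained from $R'$ by infection along these curves, Proposition~\ref{prop:rho} gives $\frac{4N}3e(H)<10^8c$. But $e(H)\geq1$ by Lemma~\ref{lem:key}, a contradiction.
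\end{proof}

We turn to the Heegaard Floer correction terms~\cite{OS}. For an odd prime $m$, put $Y_m(L)=\Sigma_m(R(L,D))$. It is obtained from $Y_m(U)$ by replacing neighborhoods of the $m$ lifts of $\alpha$ with copies of $X_L$, and this identifies the first homology groups, which are $(\Z/(2^m-1))^2$. Let $\s_0$ be the unique spin structure, and for $x\in H_1(Y_m(L))$ let $\s_x$ be its translate by the Poincar\'e dual of $x$. The following was proved by Cochran-Harvey-Horn~\cite{CHH} for $m=3$ and by Cha-Kim in general.

\begin{proposition}[{\cite[Theorem 5.4]{CK}}]\label{prop:CK}
For every odd prime $m$, some multiple $x$ of a lift of $\alpha$ satisfies $d(Y_m(U),\s_x)\leq-3/2$.\qed
\end{proposition}

\begin{lemma}\label{lem:d}
If $L=P_+(P_-(K))$ for some knot $K$, then $d(Y_m(L),\s_x)=d(Y_m(U),\s_x)$ for all $x$.
\end{lemma}

\begin{proof}
Changing a crossing in the clasp of $P_+$ turns $L$ into $U$, and changing one in the clasp of $P_-$ turns $L$ into $P_+(U)$. These changes are realized by surgeries on null-homologous curves in $X_L$, one with coefficient $+1$ and the other with coefficient $-1$. Performing them in all $m$ copies of $X_L$ turns $Y_m(L)$ into $Y_m(U)$ and $Y_m(P_+(U))$, respectively. The last two manifolds have the same correction terms, since gluing in the exterior of a smooth concordance from $P_+(U)$ to $U$ gives a homology cobordism between them.

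By the inequality for definite cobordisms \cite[Section 9]{OS}, $-1$-surgery on a null-homologous knot does not decrease $d(\cdot,\s_x)$, and $+1$-surgery does not increase it. We therefore get inequalities in both directions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
By Example~\ref{exl:smooth}, it remains to treat an unsatisfiable $\varphi$. Suppose there is a smooth concordance $Z$ from $K'_\varphi$ to a knot $A$ with trivial Alexander polynomial. Cap $A$ off with a locally flat disk whose complement has group $\Z$~\cite{FQ}. This gives a slice disk for $K'_\varphi$ whose exterior has the same integral Alexander module as the exterior of $Z$. By Proposition~\ref{prop:alpha}, the class of $\alpha$ in this module is killed by some positive integer $r$.

Choose an odd prime $m>r$, and let $Z_m$ be the $m$-fold cover of $S^3\times[0,1]$ branched along $Z$. Every prime factor of $2^m-1$ is congruent to $1$ modulo $m$, so $2^m-1$ is coprime to $r$. Hence the lifts of $\alpha$ vanish in $H_1(Z_m)$.

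The manifold $Z_m$ is a rational homology cobordism from $\Sigma_m(K'_\varphi)$ to the homology sphere $\Sigma_m(A)$, and it is spin because $m$ is odd. So $\s_x$ extends over $Z_m$ for each multiple $x$ of a lift of $\alpha$, and $d(\Sigma_m(K'_\varphi),\s_x)=d(\Sigma_m(A))$ is independent of such $x$. By Lemma~\ref{lem:d}, so is $d(Y_m(U),\s_x)$. However, $R(U,D)$ is ribbon, so $Y_m(U)$ bounds a spin rational homology ball and $d(Y_m(U),\s_0)=0$. This contradicts Proposition~\ref{prop:CK}.
\end{proof}

\section{Proof of Theorem~\ref{thm:conp}}\label{sec:conp}
A \emph{ribbon presentation} is a group presentation
\[\big\langle t_0,\dots,t_m\ \big|\ t_i=w_i^{-1}t_{j(i)}w_i\ \text{ for } 1\leq i\leq m\big\rangle,\]
where $j(i)<i$ and the $w_i$ are words in all the generators. We will show that sliceness can test whether a word is trivial in such a group. Disks come from the following case of a theorem of Cochran-Friedl-Teichner, in which the infecting string link is split.

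\begin{proposition}[{\cite[Theorem 1.5]{CFT}}]\label{prop:CFT}
Let $R$ be a knot with a slice disk, and consider an unlink in $S^3\smallsetminus R$ whose components are null-homotopic in the complement of the disk. Then any infection of $R$ along this unlink is topologically slice.\qed
\end{proposition}

For the converse we force curves to die by infecting with knots of large signature, as in Cochran-Teichner~\cite{CT}. Applying this to all the relations of a ribbon disk at once pins down the solvable quotients of its group.

\begin{theorem}\label{thm:word}
There is a polynomial time algorithm which, given a ribbon presentation of a group $G$ and a word $w$ of exponent sum zero, draws a knot $K$ such that:
\begin{enumerate}
\item if $w=1$ in $G$, then $K$ is topologically slice;
\item if $w$ is nontrivial in some PTFA quotient of $G$, then $K$ is not topologically slice.
\end{enumerate}
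\end{theorem}

\begin{proof}
Draw disjoint disks $D_0,\dots,D_m$, an arc from $\partial D_{j(i)}$ to $\partial D_i$ for each $i\geq1$, and a separate round circle $\eta$. Extend disjoint thin tongues from the disks, one for each letter of the input words, so that the signed intersections with the disks spell $w_i$ along the $i$th arc and $w$ along $\eta$. Join the boundaries of the disks by orientation-compatible bands along the arcs. The result is a ribbon knot $R$.

The exterior $W_0$ of its ribbon disk has a handle decomposition with handles of index at most two which realizes the given presentation \cite[Section 6.2]{GS}. Dually, $W_0$ is built from $M_R$ by attaching 2-handles along meridians $b_1,\dots,b_m$ of the bands, followed by handles of higher index. The curve $\eta$ represents $w$, and $\eta\cup b_1\cup\dots\cup b_m$ is an unlink.

Let $c\geq1$ be the number of crossings in our diagram of $R$, and set $N=10^8c$. Define $K$ by infecting $R$ along each of $\eta,b_1,\dots,b_m$ by $J_N$. Each tongue needs only a bounded number of straight segments, and $R$ meets the flat disk bounded by $\eta$ once for each letter of $w$. So the construction takes polynomial time. Statement (1) follows from Proposition~\ref{prop:CFT}.

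For (2), suppose that $W$ is a slice disk exterior for $K$, and let $\pi=\pi_1(W)$. If all the infection curves lie in $\pi^{[j]}$, then they all lie in $\pi^{[j+1]}$ by Proposition~\ref{prop:rho}, since every term of the sum there equals $4N/3>10^8c$. Hence they lie in every $\pi^{[j]}$, and so does the group of each copy of $X_{J_N}$.

Let $h\colon M_K\to M_R$ be the degree one map which collapses these copies to solid tori. We conclude that $\pi_1(M_K)\to\pi/\pi^{[j]}$ factors through the surjections $\pi_1(M_K)\to\pi_1(M_R)\to G$. This defines homomorphisms
\[f_j\colon G\to\pi/\pi^{[j]}\qquad\text{with}\qquad f_j(w)=1.\]
It suffices to prove that $\ker f_j\subseteq G^{[j]}$ for all $j\geq1$, since then $w$ dies in every PTFA quotient of $G$. For $j=1$ both groups are the commutator subgroup. Assume the inclusion for some $j\geq 1$, and put $\Lambda=\Q[\pi/\pi^{[j]}]$.

On each copy of $X_{J_N}$ the coefficient system is trivial, and $h$ is a homology equivalence to a solid torus which is the identity on the boundary. So $h$ induces isomorphisms on homology and cohomology with coefficients in $\Lambda$ or $\K/\Lambda$. These commute with $\theta$ because $h$ has degree one. We may thus regard $P_W$ and $P_{W_0}$ as submodules of $H_1(M_R;\Lambda)$. The module $P_{W_0}$ is generated by lifts of the $b_i$. These curves lie in $\pi^{[j+1]}$, so they vanish in $H_1(W;\Lambda)=H_1(\pi^{[j]};\Q)$, and $P_{W_0}\subseteq P_W$.

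We claim that equality holds. Let $x\in P_W$. By Lemma~\ref{lem:duality}(1), applied to both $W_0$ and $W$, every class in $H^1(W_0;\K/\Lambda)$ evaluates to zero on the image $\overline x\in H_1(W_0;\Lambda)$ of $x$. Now $W_0$ is homotopy equivalent to the presentation complex. Relative to the circle $t_0$, its chain complex is a single map $\Theta\colon\Lambda^m\to\Lambda^m$. The circle and $W_0$ are both acyclic over $\K$, so $\Theta$ is invertible over $\K$. Also $H_1(W_0;\Lambda)$ injects into the cokernel of $\Theta$, since $t_0$ has infinite order. Each coordinate of $\Theta^{-1}$, taken modulo $\Lambda$, is a cocycle with values in $\K/\Lambda$. As all of them vanish on $\overline x$, a cycle representing $\overline x$ lies in the image of $\Theta$. Hence $\overline x=0$, proving the claim.

Finally, let $g\in\ker f_{j+1}$. A loop in $M_K$ mapping to $g$ lies in $\pi^{[j+1]}$, so its lift represents an element of $P_W=P_{W_0}$. It is therefore rationally null-homologous in the cover of $W_0$ with group $\ker f_j$. Thus $g$ vanishes in $H_1(\ker f_j;\Q)$, and so in $H_1(G^{[j]};\Q)$. This means that $g\in G^{[j+1]}$, completing the induction.
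\end{proof}

We apply Theorem~\ref{thm:word} to a word which tests divisibility. For integers $a\geq1$ and $b$, let
\[G_a=\big\langle t,x,y,z\ \big|\ txt^{-1}=x^2,\ xyx^{-1}=y^2,\ y^azy^{-a}=z^2\big\rangle\]
and let $\kappa_b$ be the commutator of $z$ and $y^bzy^{-b}$.

\begin{lemma}\label{lem:divide}
If $a$ divides $b$, then $\kappa_b=1$ in $G_a$. Otherwise $\kappa_b$ is nontrivial in a PTFA quotient of $G_a$.
\end{lemma}

\begin{proof}
If $a$ divides $b$, then one of $z$ and $y^bzy^{-b}$ is a power of the other.

For the converse, let $E$ be a PTFA group and let $u\in E$ have infinite order. The group $\langle E,s\mid usu^{-1}=s^2\rangle$ is the amalgam of $E$ and $\Z[1/2]\rtimes\langle u\rangle$ over $\langle u\rangle$. It is therefore a semidirect product $B\rtimes E$, where $B$ is a free product of copies of $\Z[1/2]$ indexed by $E/\langle u\rangle$, and $ese^{-1}$ is a nonzero element of the factor indexed by $e\langle u\rangle$. The first two lower central quotients of $B$ are the direct sum of the factors and the direct sum of their pairwise tensor products. Both are torsion-free, so
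\[E(u)=\big(B/[B,[B,B]]\big)\rtimes E\]
is PTFA. In this group $s$ has infinite order, and $s$ does not commute with $ese^{-1}$ for any $e\in E\smallsetminus\langle u\rangle$.

Starting from $E=\langle t\rangle$, apply this construction with $(u,s)$ equal to $(t,x)$, $(x,y)$, and $(y^a,z)$ in turn. We obtain a PTFA quotient of $G_a$. If $a$ does not divide $b$, then $y^b\notin\langle y^a\rangle$, so $\kappa_b$ survives.
\end{proof}

The next lemma is Plaisted's encoding of satisfiability by roots of unity~\cite{Pla}, in the form we need. Let $p_1,\dots,p_n$ be the first $n$ primes and let $q$ be their product. Define polynomials
\[Q_{v_i}(X)=\sum_{j=0}^{p_i-1}X^{jq/p_i},\qquad Q_{\overline v_i}(X)=p_i-Q_{v_i}(X),\qquad Q(X)=\prod_{S}\sum_{\ell\in S}Q_\ell(X),\]
where $S$ runs over the $r$ clauses of $\varphi$. Let $k$ be the least integer with $2^k\geq(6p_n)^r+2$.

\begin{lemma}\label{lem:plaisted}
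The integer $a=2^{kq}-1$ divides $b=Q(2^k)$ if and only if $\varphi$ is unsatisfiable.
\end{lemma}

\begin{proof}
A $q$th root of unity $\zeta$ determines the assignment in which $v_i$ is true exactly when $\zeta^{q/p_i}=1$, and every assignment arises in this way. The value $Q_\ell(\zeta)$ is a positive integer if $\ell$ is true and is zero otherwise. So $Q(\zeta)\neq0$ exactly when the assignment satisfies $\varphi$. Hence $\varphi$ is unsatisfiable if and only if the remainder $\overline Q$ of $Q$ modulo $X^q-1$ is zero.

We have $b\equiv\overline Q(2^k)$ modulo $a$. The absolute values of the coefficients of $\overline Q$ sum to at most $(6p_n)^r\leq2^k-2$. So if $\overline Q\neq0$, then $0<|\overline Q(2^k)|<a$.
\end{proof}

These integers have exponentially many digits. We represent them by short words using repeated conjugation, much as in the power circuits of Myasnikov-Ushakov-Won~\cite{MUW}.

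\begin{proposition}\label{prop:compress}
For $a$ and $b$ as in Lemma~\ref{lem:plaisted}, one can construct from $\varphi$, in polynomial time, a ribbon presentation of $G_a$ and a word representing $\kappa_b$.
\end{proposition}

\begin{proof}
Suppose we have a ribbon presentation of a group $G$ and a word $u$. Introduce a new generator $s'$ for each letter $s^{\pm1}$ of $u$, and let $u'$ be the corresponding word in the new generators. For any word $g$, adding the relations $s'=g^{-1}sg$ gives another ribbon presentation, in which $u'=g^{-1}ug$. We use this in two ways.
\begin{enumerate}
\item[(A)] \emph{Shortening.} Let $g$ be a word in the old generators with $ugu^{-1}=g^2$ in $G$. Then the group is unchanged, and $g$ equals $u'u^{-1}$, a word only twice as long as $u$.
\item[(B)] \emph{Extending.} Let $g$ be the word $u'u^{-1}$. Taking $g$ as a generator and eliminating the $s'$, we see that the new group is $\langle G,g\mid ugu^{-1}=g^2\rangle$.
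\end{enumerate}

Begin with $\langle t\rangle$. Apply (B) with $u=t$ to adjoin $x$, and then with $u=x$ to adjoin $y$. These are words of lengths two and four. By (A), any word representing a power of $x$ can be replaced by one of length two, and any word representing a power of $y$ by one of length four.

By repeated squaring and shortening, we obtain a word of length two for $x^e$ in $O(\log e)$ steps. We need this for polynomially many exponents $e\leq kq$, each with polynomially many digits. Since $x^ey^dx^{-e}=y^{2^ed}$, we get a short word for $y^a=x^{kq}yx^{-kq}y^{-1}$. Likewise, given a word of length four for $y^d$ and a clause $S$, we can write the power of $y$ with exponent $d\sum_{\ell\in S}Q_\ell(2^k)$ as a product of at most $6p_n$ words of the form $x^ey^{\pm d}x^{-e}$, and then shorten it. Doing so for each clause in turn gives a word of length four for $y^b$.

Finally, apply (B) with $u$ the word for $y^a$ to adjoin $z$. We have made polynomially many moves, each adding at most four relations of polynomial length.
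\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conp}]
Given $\varphi$, apply the algorithm of Theorem~\ref{thm:word} to the presentation and word of Proposition~\ref{prop:compress}. By Lemmas~\ref{lem:divide} and~\ref{lem:plaisted}, the resulting knot is topologically slice if and only if $\varphi$ is unsatisfiable. So topological sliceness is coNP-hard. It is NP-hard by Theorem~\ref{thm:main}, so its membership in either class would imply $\NP=\coNP$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:word} turns any lower bound for this kind of word problem into a lower bound for sliceness. In particular, a negative answer to the following question would show that topological sliceness is undecidable.
\end{remark}

\begin{problem}
Is there an algorithm which halts on every ribbon presentation and word, accepts whenever the word is trivial, and rejects whenever the word survives in a PTFA quotient?
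\end{problem}

\end{document}
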